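\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\vol}{vol}

\title{\MakeUppercase{A Fast Algorithm for Decremental Distances in Minor-Free Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Filtser et al.\ (FOCS 2024) showed that $(1+\eps)$-approximate distances between all pairs of vertices of a dynamic planar graph can be maintained in $n^{o(1)}$ time per operation. It has been open whether polylogarithmic time is possible, even if edges are only deleted, and whether anything comparable holds beyond planar graphs. We answer both questions for deletions and length increases. For $K_t$-minor-free graphs with edge lengths at most $W$, we give a deterministic oracle of stretch $1+\eps$ whose amortized update time and worst-case query time are polynomial in $t$, $1/\eps$ and $\log(nW)$.
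\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with positive edge lengths. A \emph{distance oracle} of \emph{stretch} $\alpha$ for $G$ is a data structure that, given vertices $u$ and $v$, returns a number between $d(u,v)$ and $\alpha\, d(u,v)$. The oracle is \emph{decremental} if it supports deleting an edge and increasing the length of an edge. It is \emph{fully dynamic} if edges may also be inserted. After results of Klein and Subramanian \cite{KS} and of Abraham, Chechik and Gavoille \cite{ACG}, with operation times of roughly $n^{2/3}$ and $n^{1/2}$, Filtser, Goranci, Patel and Probst Gutenberg \cite{FGPP} obtained the following.

\begin{thm}[Filtser et al.\ 2024]\label{thm:old}
For fixed $\eps>0$, planar $n$-vertex graphs with polynomially bounded edge lengths have a fully dynamic distance oracle of stretch $1+\eps$ with $n^{o(1)}$ update and query time.
\end{thm}

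Static oracles do better in two respects. They have only polylogarithmic overhead in space and query time \cite{Thorup}, and they exist for every proper minor-closed class \cite{AG,CCLMST}. Neither feature has been matched for changing graphs:
\begin{itemize}
\item Abboud and Dahlgaard \cite{AD} single out polylogarithmic time as a major goal for dynamic planar distances. They show that it cannot be achieved by exact fully dynamic oracles unless the APSP conjecture fails.
\item Abraham et al.\ \cite{ACDGW} achieve stretch $1+\eps$ for planar graphs in time $\eps^{-3}M^4\log^{O(1)}n$, provided that all distances stay within a factor $M$ of their initial values. One deletion can violate this condition.
\item For minor-free graphs, Goranci, Henzinger and Peng \cite{GHP} obtain constant stretch with update time roughly $n^{6/7}$. They remark that it is unclear how to extend the planar oracle of \cite{ACG} to these graphs.
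\item The decremental all-pairs structures designed for minor-free graphs, which also handle directed graphs, have polynomial query time \cite{Karczmarz} or polynomial amortized update time \cite{KZ}.
\end{itemize}

This raises the question of whether a decremental oracle of stretch $1+\eps$ can have near-linear total update time and polylogarithmic query time. To our knowledge this was open even for unweighted planar graphs. We show that it can, for every excluded minor.

\begin{thm}\label{thm:main}
There is a deterministic algorithm that, given $t\ge 3$, $\eps\in(0,1]$ and an $n$-vertex $K_t$-minor-free graph with edge lengths in $\{1,\dots,W\}$, maintains a decremental distance oracle of stretch $1+\eps$, as long as all finite lengths remain in this range. Preprocessing and any $q$ updates take a total of $(n+q)\,\Psi$ time and each query takes $\Psi$ time, where
\[ \Psi=\bigl(t\,\eps^{-1}\log(nW)\bigr)^{O(1)} \]
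and the exponent is an absolute constant.

The estimates for any $k$ pairs of vertices, chosen online, can be maintained explicitly in an additional $k\Psi$ total time.
\end{thm}

The starting point is the idea behind Morin's $O(n\log n)$ algorithm for the product structure of planar graphs \cite{Morin}. That algorithm cannot control how evenly its subproblems split. It therefore searches from all sides simultaneously, so that each split is paid for by its smallest part and each element pays only $O(\log n)$ times. We face the same difficulty when an adversary pulls apart a cluster of small diameter, and we respond in the same way. The bound that results is structural as well as algorithmic: \emph{over the entire sequence of updates}, each vertex belongs to polylogarithmically many clusters. This lets us apply the excluded minor to paths that exist at different times, and hence give each vertex one short list of hubs that serves it throughout.

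Simultaneous search goes back to Even and Shiloach \cite{ES}, and Chuzhoy \cite{Chuzhoy} and Chuzhoy and Zhang \cite{CZ} use it to maintain covers much like ours, for oracles of large stretch in general graphs. Other borrowed ideas are credited where they appear.

Section~\ref{sec:covers} adapts the simultaneous search to covers. Section~\ref{sec:anchors} brings in the excluded minor. Section~\ref{sec:hubs} selects the hubs, and Section~\ref{sec:oracle} proves Theorem~\ref{thm:main}. Section~\ref{sec:discussion} gives consequences and open problems.

\section{Covers and the Simultaneous Search}\label{sec:covers}

Throughout, $G$ is a simple $K_t$-minor-free graph with $n\ge 2$ vertices. A deletion sets a length to $\infty$, so $G$ itself never changes. \emph{Time} $\tau$ refers to the state after $\tau$ updates. We write $d_\tau$ for distance and $B_\tau(v,r)$ for the closed ball at time $\tau$, and omit $\tau$ for the current time. Distances never decrease. The distance between two sets is the least distance between their elements, and $|Q|$ is the length of a path $Q$. Logarithms are binary.

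A quantity is \emph{small} if it is at most $(t\eps^{-1}\log(nW))^{O(1)}$, and $\Ot(x)$ means $x$ times a small quantity. The graph $G$ has $O(nt\sqrt{\log t})=\Ot(n)$ edges \cite{Kostochka,Thomason}. We may assume that $1/\eps$ is an integer. All numbers that we compute are rationals with a small number of bits, and all dictionaries are balanced search trees.

A \emph{$(D,\alpha)$-watcher} for a pair $u,v$ is a number $z$, maintained from the time it is requested, such that
\begin{itemize}
\item $z\ge d(u,v)$ always, and $z\le\alpha\, d(u,v)$ whenever $d(u,v)\le D$; and
\item $z$ changes a small number of times in total, and each change is reported.
\end{itemize}
We increase $D$ one scale at a time, as is common in decremental algorithms \cite{HKN}. Until Section~\ref{sec:time} we fix $D>0$, $\alpha\in[1,2]$ and $\eta\in(0,1/4]$ with $1/\eta$ small. We assume that $(D,\alpha)$-watchers, called \emph{old watchers}, are available on request, and we do not count the time needed to maintain them. Our goal is to build $(3D/2,(1+\eta)\alpha)$-watchers.

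Let
\[ \lambda:=\lceil\log(4n^2)\rceil,\qquad p:=\lambda^2,\qquad \beta:=16\lambda^4 .\]
A \emph{$\rho$-cover} is a collection of nonempty vertex sets, called \emph{clusters}. New clusters may be created at any time, but an existing cluster can only lose vertices. After each update has been processed, we require:
\begin{enumerate}
\item[(C1)] Each vertex $v$ has a designated cluster, its \emph{home}, that contains $B(v,\rho)$.
\item[(C2)] Any two vertices of a cluster are at distance at most $\beta\rho$ in $G$.
\item[(C3)] Each vertex has belonged to at most $p$ clusters since the start.
\end{enumerate}
By (C3), at most $np$ clusters are ever created.

We begin with the single cluster $V(G)$, which is the home of every vertex. Let $\vol(X):=\sum_{v\in X}(1+\deg_G v)$, so that $\vol(V(G))\le n^2$. A vertex that currently lies in $i$ clusters has \emph{weight} $w(v):=2^i$.

A \emph{search} from a vertex $y$ of a cluster $C$ runs Dijkstra's algorithm in $G[C]$. Write $\Gamma(r)$ for the ball of radius $r$ around $y$ in $G[C]$. As in the usual ball-growing method \cite{AP}, the search stops at the first $r\in\{0,2\rho,4\rho,\dots\}$ for which
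\begin{equation}\label{eq:ring}
 w\bigl(\Gamma(r+2\rho)\setminus\Gamma(r)\bigr)\le w(\Gamma(r))/(2\lambda^2),
\end{equation}
and returns $C':=\Gamma(r+2\rho)$. Counting one step for each vertex settled and each incident edge scanned, it takes exactly $\vol(C')$ steps.

If $\vol(C')\le\vol(C)/2$, we are allowed to \emph{cut}. A cut makes $C'$ a new cluster and removes $\Gamma(r)$ from $C$. Each vertex of $\Gamma(r+\rho)$ whose home was $C$ gets $C'$ as its home.

\begin{lem}\label{lem:cuts}
Any sequence of cuts and updates preserves (C1) and (C3), and every search has $r+2\rho\le r^*:=4\lambda^3\rho$.
\end{lem}

\begin{proof}
If $C$ is the home of $v$, then all of $B(v,\rho)$ is within distance $\rho$ of $v$ in $G[C]$. This ball is therefore contained in $C'$ if $v\in\Gamma(r+\rho)$, and disjoint from $\Gamma(r)$ otherwise. Updates only shrink balls, so (C1) holds.

Regard a vertex as having one copy in each cluster that contains it. A cut moves the copies in $\Gamma(r)$ from $C$ to $C'$ and makes new copies of the other vertices of $C'$. Each move at least halves the volume of the cluster holding the copy, so a copy moves at most $\lambda-2$ times.

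We claim that the total weight $\Phi$ never exceeds $4n$. Initially $\Phi=2n$. If $\Phi\le4n$ before some cut, then after it each vertex has at most $\log(4n)+1\le\lambda$ copies. So each vertex has been in the set $\Gamma(r)$ of at most $\lambda^2$ cuts. Every cut increases $\Phi$ by the left side of \eqref{eq:ring}, and weights never decrease. Hence $\Phi\le 2n+\Phi/2$ after this cut, proving the claim. Each vertex thus has at most $\lambda$ copies, each of which visits at most $\lambda$ clusters. This is (C3).

Each failure of \eqref{eq:ring} multiplies $w(\Gamma(r))$ by more than $1+1/(2\lambda^2)$. This weight lies between $2$ and $4n$, so there are at most $2\lambda^2\log(2n)\le2\lambda^3-1$ failures.
\end{proof}

It remains to decide when to cut. Assume $\beta\rho\le D$. When a cluster $C$ is created, place its vertices at the leaves of a binary tree of height $\lceil\log n\rceil\le\lambda/2$. The \emph{leader} of a node is the leftmost leaf below it that is still in $C$, if there is one. For each two siblings that both have leaders, we keep an old watcher for the two leaders.

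Suppose that one of these watchers, for $u,v\in C$, exceeds $4r^*$. Since $\alpha\le2$ and $2r^*\le D$, we have $d(u,v)>2r^*$. We run the searches from $u$ and from $v$ simultaneously, alternating single steps, until one of them stops. If both were completed they would return disjoint sets, by Lemma~\ref{lem:cuts}. The one that stops first therefore returns a set of volume at most $\vol(C)/2$, and we cut.

We repeat this until no current watcher exceeds $4r^*$. Every vertex of a cluster is then within distance $(\lambda/2)\cdot4r^*=\beta\rho/2$ of the leader of the root, which gives (C2).

\subsection{Running-Time Analysis}

The two searches that lead to a new cluster $C'$ take $\Ot(\vol(C'))$ time together. By (C3), the volumes of all clusters at their creation sum to at most $p\vol(V(G))=\Ot(n)$. Removing a vertex from a cluster changes $O(\lambda)$ leaders. We have shown the following.

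\begin{lem}\label{lem:cover}
If $\beta\rho\le D$, then a $\rho$-cover can be maintained in $\Ot(n)$ total time using $\Ot(n)$ old watchers. This remains true if additional cuts are made.
\end{lem}

\section{Bottlenecks and Anchors}\label{sec:anchors}

Fix a $\rho$-cover. A \emph{stop} is a pair $(x,\tau)$ of a vertex and a time. Its \emph{ball} is $B_\tau(x,\rho/2)$ and its \emph{guard} is the cluster that was the home of $x$ at time $\tau$. A \emph{route} between $u$ and $v$ is a set of stops such that the union of their balls contains $u$ and $v$ and induces a connected subgraph of $G$. The guards of a route are the guards of its stops. Different stops of a route may have different times.

The next lemma says that any system of short routes has a bottleneck. Its first half is the almost-embedding argument of Korhonen and Lokshtanov \cite{KL}; see also \cite{BKLLM}. Its second half is where (C3) is essential.

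\begin{lem}\label{lem:bottleneck}
Let $(x_a)_{a\in A}$ be a nonempty finite family of vertices. For each $(a,a')\in A^2$, fix a probability distribution on routes between $x_a$ and $x_{a'}$ with at most $L$ stops. Choose $(a,a')$ uniformly and then choose a route for it. Then some cluster guards this route with probability at least $1/(4t^4Lp)$.
\end{lem}

\begin{proof}
Say that two routes \emph{collide} if a ball of one meets a ball of the other. We first show that two independent random routes collide with probability at least $1/(2t^4)$.

Suppose not. Subdivide each edge of $K_t$ twice. Assign an independent uniform element of $A$ to each vertex of the resulting graph. For each edge $e$, independently choose a route for the elements at its ends, and let $H_e$ be the union of its balls. Edges with no common end receive independent routes, and there are fewer than $2t^4$ pairs of edges. So in some outcome $H_e\cap H_f=\emptyset$ whenever $e$ and $f$ have no common end.

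For each vertex $i$ of $K_t$, let $H_i$ be the union of the sets $H_e$ with $e$ incident to $i$. The sets $H_i$ are connected and pairwise disjoint. If $e$ is the middle edge between $i$ and $j$, then $H_e$ meets $H_i$ and $H_j$, so it contains a path between them whose interior avoids both. This path avoids every other $H_l$ and the sets of all other middle edges. We obtain a $K_t$ minor, a contradiction.

Now suppose that the balls of $(x,\tau)$ and $(x',\tau')$ meet, where $\tau\le\tau'$. Since $d_\tau\le d_{\tau'}$, we have $d_\tau(x,x')\le\rho$. By (C1), the guard of $(x,\tau)$ contained $x'$ at time $\tau$. So in any collision, one route is guarded by a cluster that has at some time contained the vertex of a stop of the other. Given the other route, (C3) leaves at most $Lp$ such clusters. If every cluster guards the random route with probability at most $\pi$, then $1/(2t^4)\le 2Lp\pi$.
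\end{proof}

We now set
\[ J:=\lfloor\log(np)\rfloor,\qquad \Delta:=\frac{\eta D}{12(J+1)(J+4)},\qquad \rho:=\frac{\Delta}{\beta},\qquad \delta:=\frac{\rho}{2\beta}. \]
Note that $D/\delta$ is small. We maintain a \emph{fine} $\delta$-cover and a \emph{coarse} $\rho$-cover, updating the fine cover first. Fine clusters have diameter at most $\rho/2$ and coarse clusters have diameter at most $\Delta$. From now on, $r^*=4\lambda^3\rho$ refers to the coarse cover.

We would like each coarse cluster to have a centre that rarely changes. A vertex will not do, because the adversary can keep isolating the vertex we choose. Instead, each coarse cluster $Y$ gets a growing set of fine clusters, its \emph{anchors}, which we place at bottlenecks.

The \emph{$x$-marks} of a path $Q$ are its first vertex and then, repeatedly, the first vertex that is more than $x$ further along $Q$ than the previous mark. There are at most $|Q|/x+1$ of them. Each vertex of $Q$ is within distance $x$ of the last mark at or before it. Let $L_0:=4r^*/\delta+1$ and $\gamma:=1/(64t^4L_0p)$.

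Whenever $Y$ meets none of its anchors, and in particular when it is new, we \emph{refresh} it:
\begin{enumerate}
\item Search from any $y\in Y$. If a cut is allowed, make it and repeat this step. Otherwise the search has returned a set $X$ with $\vol(X)>\vol(Y)/2$.
\item Compute a shortest-path tree $T$ of $G[Y]$ from $y$. While $Y$ has a vertex that is not within distance $2r^*$ of $y$ in $T$, search from that vertex and cut. The cut is allowed because the set returned is disjoint from $X$, which stays in $Y$.
\item For each $v\in Y$, take the $(\delta/2)$-marks of the path in $T$ from $y$ to $v$. Together with the current time, they form a route of the fine cover with at most $L_0$ stops. Select as an anchor every fine cluster that guards at least $\gamma|Y|$ of these $|Y|$ routes.
\end{enumerate}
The fine home of $y$ is selected, so $Y$ now meets an anchor. After each update we apply refreshes and the cuts of Section~\ref{sec:covers} until neither is required.

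\subsection{Running-Time Analysis}

Group the refreshes of $Y$ by the value of $\lfloor\log|Y|\rfloor$ in Step~3. There are at most $\lambda$ groups. Consider a group of $k$ refreshes, and let $A$ be the set $Y$ in Step~3 of the last one. For $a,a'\in A$, choose one of the $k$ refreshes uniformly and take the union of its routes to $a$ and to $a'$. This is a route between $a$ and $a'$ with at most $2L_0$ stops.

A fine cluster $F$ is selected in at most one refresh of $Y$. Indeed, once $F$ is an anchor, any later refresh starts with $F\cap Y=\emptyset$, so $F$ guards none of its stops. In a refresh of the group that does not select $F$, it guards fewer than $\gamma|Y|\le2\gamma|A|$ routes. Hence $F$ guards the random route with probability at most $1/k+4\gamma$. Lemma~\ref{lem:bottleneck} gives $1/k+4\gamma\ge8\gamma$, that is, $k\le1/(4\gamma)$.

A refresh selects at most $L_0/\gamma$ anchors. Apart from searches that end in cuts, it takes $\Ot(\vol(Y))$ time, since the lists of marks can be computed down the tree $T$. To detect when a refresh is needed, we maintain all nonzero values $|F\cap Y|$; a change of membership affects at most $p$ of them. This proves the following.

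\begin{lem}\label{lem:anchors}
The two covers and the anchors can be maintained in $\Ot(n)$ total time using $\Ot(n)$ old watchers. After each update, every coarse cluster meets one of its anchors. Each coarse cluster acquires at most $\kappa:=\lambda L_0/(4\gamma^2)$ anchors, which is a small number.
\end{lem}

\section{Choosing Hubs}\label{sec:hubs}

We next give each vertex a short list of hubs. The lists are related to $2$-hop labels \cite{CHKZ} and weak colouring orders \cite{KY}, but they must be built online and may only grow.

We work in an auxiliary graph $U$ whose vertices are called \emph{cells}. For a fine cluster $F$ and a coarse cluster $Y$, the cell $(F,Y)$ is created at the first time $\tau$ at which, with both covers updated, some $x\in F$ has coarse home $Y$. Its stop is $(x,\tau)$, its guard is $Y$, and its \emph{members} are the vertices of $F$ at time $\tau$. None of these changes later. The members lie in $B_\tau(x,\rho/2)$, and hence in $Y$ at time $\tau$. Two cells are adjacent if their sets of members intersect or are joined by an edge of $G$. It follows that the stops along any walk in $U$ form a route of the coarse cover.

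By (C3), each vertex is a member of at most $p^2$ cells. So $U$ has at most $N:=np^2$ cells and $\Ot(n)$ edges, and it can be maintained in $\Ot(n)$ total time. At most $p$ cells have first entry $F$, since a vertex that is still in $F$ has belonged to all of their guards.

Let $R:=\lfloor2D/\delta\rfloor+2$. A walk in $U$ \emph{avoids} a set $Z$ of coarse clusters if none of its cells has its guard in $Z$. The following consequence of Lemma~\ref{lem:bottleneck} is proved in Appendix~\ref{app:separation}. It is used only in the analysis.

\begin{lem}\label{lem:separation}
There is a small integer $\zeta\ge1$, depending only on $n$, $t$ and $R$, with the following property. Let $A$ be a set of cells and let $b\ge1$. Consider any collection of walks in $U$ with at most $R$ steps that start in $A$, with at most one walk for each pair of first and last cell. Then there are sets $Z(a)$ of coarse clusters, for $a\in A$, such that
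\begin{enumerate}
\item $|Z(a)|\le\zeta$ for each $a$, and $\bigl|\bigcup_aZ(a)\bigr|\le\zeta|A|/b$; and
\item for each cell $c$, there are at most $b$ cells $a$ for which the collection has a walk from $a$ to $c$ that avoids $Z(a)$.
\end{enumerate}
\end{lem}

Each coarse cluster has a \emph{level}, which is initially $0$ and never decreases. The level of a vertex is the level of its current coarse home. A \emph{hub} is a pair $(j,F)$ in which $F$ is an anchor of a cluster that has, or once had, level $j$. If $(j,F)$ is a hub, then every cell with first entry $F$ is a \emph{$j$-source}. Let
\[ b:=32(R+1)\zeta\kappa p,\qquad n_j:=np/2^j,\qquad \theta_j:=4(R+1)N/n_j\ \ge1 .\]

For each $j\ge0$ we run the following process. It calls a coarse cluster \emph{blocked} if its level exceeds $j$, and a cell blocked if its guard is. It keeps its own \emph{price} $\omega(c)$ for each cell, initially $1$, and its own \emph{account} for each coarse cluster, initially $0$.

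\paragraph{Tokens.} Each $j$-source $a$ explores $U$ by placing \emph{tokens} $(a,i)$, with $0\le i\le R$, on cells. The token $(a,0)$ may be placed on $a$. The token $(a,i)$ may be placed on any neighbour of a cell that holds $(a,i-1)$, and it stores a pointer to that token. A cell holds at most one copy of each token. No token is ever placed on a blocked cell, but a token remains in use if its cell becomes blocked later.

\paragraph{Entries.} The first time ever that a token of $a$ is placed on $c$, we record a permanent \emph{entry} $(a,c)$. The pointers give a walk from $a$ to $c$, which we call the walk of the entry. The \emph{cost} of the entry is $\omega(c)/(4b)$. We add this cost to $\omega(c)$, and to the account of each distinct guard on the walk. Any unblocked cluster whose account has reached $\theta_j$ is immediately \emph{promoted} to level $j+1$. Exponential prices of this kind are standard in online routing \cite{AAP}.

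\paragraph{Epochs.} Let $I_a$ be the total cost of the entries of $a$ so far. The life of $a$ is divided into \emph{epochs}. An epoch ends as soon as $\theta_j+I_a$ is at least $1+1/b$ times its value at the start of the epoch. We then erase all tokens of $a$, but not its entries, and $a$ explores again from scratch.

\medskip
After each update we run these processes, in any order, until no token can be placed. The \emph{hub list} $\HH(v)$ of a vertex $v$ consists of the hubs $(j,F)$ for which process $j$ has an entry $(a,c)$ such that $a$ has first entry $F$ and $v$ is a member of $c$.

\subsection{Level Analysis}

We show by induction that at most $n_j$ clusters ever have level $j$. Since $n_{J+1}<1$, this implies that no level exceeds $J$. The case $j=0$ follows from (C3).

Assume the bound for $j$, and stop the algorithm at any moment. Write $\theta:=\theta_j$. Let $A$ be the set of $j$-sources, so that $|A|\le\kappa p\,n_j$. Let $I:=\sum_aI_a$. The prices sum to at most $N+I$.

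Just before an entry $(a,c)$ is made, the guard of $c$ is unblocked, so its account is less than $\theta$. That account has received every earlier increase of $\omega(c)$. Hence $\omega(c)<1+\theta\le2\theta$ at that moment. Therefore
\begin{equation}\label{eq:price}
\text{every entry costs at most $\theta/b$, and every price is at most $3\theta$.}
\end{equation}

Apply Lemma~\ref{lem:separation} to the walks of the entries. Each entry $(a,c)$ is of at least one of three kinds.
\begin{enumerate}
\item \emph{Its walk avoids $Z(a)$.} Each cell $c$ has at most $b$ such entries, and each costs at most $1/(4b)$ times the final price of $c$. Their total cost is at most $(N+I)/4$.

\item \emph{Its walk has a guard $Y\in Z(a)$ that was unblocked just before the entry was made.} By \eqref{eq:price}, a cluster receives at most $2\theta$ while it is unblocked. The total cost of these entries is at most $2\theta\zeta|A|/b$.

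\item \emph{Its walk has a guard $Y\in Z(a)$ that was already blocked.} All tokens along the walk were placed in the current epoch of $a$, on cells that were unblocked at the time. So $Y$ became blocked during this epoch. For each $a$ there are at most $\zeta$ such epochs. By \eqref{eq:price}, the entries of one epoch cost at most $(\theta+I_a)/b+\theta/b$. The total cost of these entries is at most $2\zeta(\theta|A|+I)/b$.
\end{enumerate}
Since $b\ge8\zeta$, adding these bounds gives $I\le N/4+I/2+4\zeta\theta|A|/b$, and so
\[ I\le N/2+8\zeta\theta|A|/b .\]
Each cost is added to at most $R+1$ accounts. The number of clusters promoted by process $j$ is therefore at most
\[ \frac{(R+1)I}{\theta}\le\frac{(R+1)N}{2\theta}+\frac{8(R+1)\zeta\kappa p\,n_j}{b}=\frac{n_j}{8}+\frac{n_j}{4}\le n_{j+1}. \]
These are the only clusters that ever have level $j+1$, which completes the induction.

\subsection{Running-Time Analysis}

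For $j\le J$ we have $\theta_j\le4(R+1)N$. Each entry at a cell multiplies its price by $1+1/(4b)$. By \eqref{eq:price}, a cell has $O(b\log(RN))$ entries in each process. Every hub list thus has small size.

Also by \eqref{eq:price}, $I_a\le3\theta_jN$, so each source has $O(b\log N)$ epochs. A cell receives tokens only from sources for which it has an entry, and at most $R+1$ in each epoch. So only a small number of tokens are ever placed on any one cell. When a token is placed, we queue the neighbours of its cell as candidates. When an edge is added to $U$, we inspect the tokens at its ends. A candidate rejected because it is blocked need not be reconsidered, since blocking is permanent. The total time is $\Ot(n)$.

\begin{lem}\label{lem:hubs}
The hub lists only grow, have small size, and can be maintained in $\Ot(n)$ total time. After each update the following hold.
\begin{enumerate}
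\item[(H1)] Let $(j,F)$ be a hub, and let $Q$ be a path from a vertex of $F$ to a vertex $x$. If $|Q|\le2D$ and all vertices of $Q$ have level at most $j$, then $(j,F)\in\HH(x)$.
\item[(H2)] Let $Q$ be a path with $|Q|\le D$. There is a hub $(j,F)$ that belongs to $\HH(x)$ for every $x\in V(Q)$, such that $d(F,V(Q))\le(J+1)\Delta$ and $j$ is at least the largest level on $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Only (H1) and (H2) remain to be proved. Let $c(v)$ be the cell formed by the current fine and coarse homes of $v$. By (C1), its members include $B(v,\delta)$.

For (H1), let $v_0,\dots,v_l$ be the $\delta$-marks of $Q$, so that $v_0\in F$ and $l\le2D/\delta$. Let $a$ be the cell formed by $F$ and the coarse home of $v_0$. It is a $j$-source. In the sequence $a,c(v_0),\dots,c(v_l),c(x)$, consecutive cells are equal or adjacent, and no cell is blocked in process $j$. This gives a walk with at most $R$ steps. Since no further token can be placed, $c(x)$ holds a token of $a$.

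For (H2), start with the subgraph $H:=Q$. Take a vertex $v$ of largest level $j$ in $H$. The coarse home of $v$ meets one of its anchors $F$, so $(j,F)$ is a hub and there is a path of length at most $\Delta$ from $v$ to $F$. Add this path to $H$. If the largest level in $H$ has increased, repeat. At most $J+1$ paths are added. At the end, $H$ is connected, meets $F$, has no level above $j$, and has total length at most $D+(J+1)\Delta\le2D$. Now apply (H1).
\end{proof}

\section{A Faster Oracle}\label{sec:oracle}

A shortest path of length at most $3D/2$ splits into two halves that are within the range of the old watchers, and (H2) gives each half a hub. It remains to maintain the distance between the two hubs. The paths that witness this distance may change very often. We therefore never let an estimate decrease, as in the monotone Even--Shiloach tree of Henzinger, Krinninger and Nanongkai \cite{HKN}.

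A \emph{variable} has a changing set of \emph{terms}. Each term is a sum of at most four constants, edge lengths, old watchers or other variables. When the variable is created, and after each later update, we take the minimum of its terms, which is $\infty$ if there are none. The \emph{value} of the variable is the largest of these minima so far, rounded up to a multiple of $\Delta$, and replaced by $\infty$ if it exceeds $4D$. A value changes at most $4D/\Delta+2$ times. We will use two immediate facts:
\begin{enumerate}
\item[(V1)] The value is at least the current minimum of the terms.
\item[(V2)] If $x\le4D$ and, at every time since the variable was created, some term was at most $x-\Delta$, then the value is at most $x$.
\end{enumerate}

Some variables need a \emph{representative}, that is, a current vertex, of a fine cluster. Each variable has its own representatives, and one is replaced when it leaves its cluster. Appendix~\ref{app:ds} shows how to keep the number of replacements low.

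Let $\ell(x_1,x_2)$ be the length of the edge $x_1x_2$, and let $\ell(x,x):=0$. Hubs $h_1=(j_1,F_1)$ and $h_2=(j_2,F_2)$ are \emph{linked} if $h_1\in\HH(x_1)$ and $h_2\in\HH(x_2)$ for some equal or adjacent vertices $x_1,x_2$. The \emph{rank} of the pair is $j_1+j_2\le2J$. We keep a variable $f(v,h)$ for each $h\in\HH(v)$ and a variable $g(h_1,h_2)$ for each linked pair. A \emph{$(u,v)$-term} is a sum
\[ f(u,h_1)+g(h_1,h_2)+f(v,h_2) \]
in which $h_1\in\HH(u)$ and $h_2\in\HH(v)$ are linked. Its rank is that of $(h_1,h_2)$. The variables are defined as follows.
\begin{itemize}
\item For $h=(j,F)$, the variable $f(v,h)$ has a representative $y\in F$. Its only term is an old watcher for $v,y$, plus $\Delta$.
\item The variable $g(h_1,h_2)$ has representatives $y_1\in F_1$ and $y_2\in F_2$, and two kinds of terms:
\begin{enumerate}
\item[(a)] $f(x_1,h_1)+\ell(x_1,x_2)+f(x_2,h_2)$, for all equal or adjacent $x_1,x_2$ with $h_1\in\HH(x_1)$ and $h_2\in\HH(x_2)$;
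\item[(b)] each $(y_1,y_2)$-term of rank greater than $j_1+j_2$, plus $2\Delta$.
\end{enumerate}
\item A \emph{new watcher} for $u,v$ is the minimum of an old watcher for $u,v$ and a variable whose terms are all the $(u,v)$-terms.
\end{itemize}
After an update we first bring the old watchers, covers, hub lists and representatives up to date. We then evaluate the variables $f$, the variables $g$ in order of decreasing rank, and finally the new watchers.

\subsection{Stretch Analysis}

Fine clusters are nonempty and have diameter at most $\Delta$. By (V1), the triangle inequality and induction in the order of evaluation, $f(v,(j,F))\ge d(v,y)$ for all $y\in F$, and $g(h_1,h_2)\ge d(y_1,y_2)$ for all $y_1\in F_1$ and $y_2\in F_2$. Hence every $(u,v)$-term is at least $d(u,v)$.

For the upper bounds, observe that $d(v,F)$ and $d(F_1,F_2)$ never decrease, because clusters only shrink. A representative $y\in F$ satisfies $d(v,y)\le d(v,F)+\Delta$. So (V2) gives, for $h=(j,F)\in\HH(v)$,
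\begin{equation}\label{eq:f}
 f(v,h)\le\alpha\bigl(d(v,F)+3\Delta\bigr)\qquad\text{whenever } d(v,F)\le D-\Delta .
\end{equation}
Let $\Lambda:=(J+4)\Delta$, so that $12(J+1)\Lambda=\eta D\le D/4$.

\begin{lem}\label{lem:g}
At any time, if $h_1=(j_1,F_1)$ and $h_2=(j_2,F_2)$ are linked with rank $s$ and $d(F_1,F_2)\le3D/2+2(s+1)\Lambda$, then
\[ g(h_1,h_2)\le\alpha\bigl(d(F_1,F_2)+6(2J+1-s)\Lambda\bigr). \]
\end{lem}

\begin{proof}
We use downward induction on $s$, for all times at once. The claimed bound is at most $2(3D/2+12(J+1)\Lambda)\le4D$. At earlier times the hypothesis on $d(F_1,F_2)$ also held, and the bound was no larger. By (V2), it suffices to find, at any time when the hypothesis holds, a term that is at least $\Delta$ below the bound.

Write $d:=d(F_1,F_2)$. Let $Q$ be a shortest path between the current representatives $y_1$ and $y_2$, so that $|Q|\le d+2\Delta$. Remove a middle edge $x_1x_2$ of $Q$ to obtain paths $Q_i$ from $y_i$ to $x_i$, each of length at most $|Q|/2$. If $Q$ is a single vertex, let $Q_1=Q_2=Q$. Then
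\begin{equation}\label{eq:half}
 |Q_i|+(J+2)\Delta\le3D/4+(2J+2)\Lambda\le D .
\end{equation}

For $i\in\{1,2\}$ we choose a hub $h_i'=(j_i',F_i')$. If every vertex of $Q_i$ has level at most $j_i$, let $h_i':=h_i$ and apply (H1). Otherwise take $h_i'$ from (H2), so that $j_i'>j_i$. In both cases $h_i'\in\HH(y_i)\cap\HH(x_i)$, and some vertex $z_i$ of $Q_i$ has $d(z_i,F_i')\le(J+1)\Delta$. In particular, $h_1'$ and $h_2'$ are linked. By \eqref{eq:half}, inequality \eqref{eq:f} applies to $f(x_i,h_i')$ and $f(y_i,h_i')$.

Suppose that $h_1'=h_1$ and $h_2'=h_2$. Then the term of kind (a) for $x_1,x_2$ is at most $\alpha(|Q|+6\Delta)\le\alpha(d+8\Delta)$. This suffices, since $9\Delta\le6\Lambda$ and $s\le2J$.

Otherwise $(h_1',h_2')$ has rank at least $s+1$. Also
\[ d(F_1',F_2')\le|Q[z_1,z_2]|+2(J+1)\Delta\le d+2\Lambda, \]
so the induction hypothesis applies to this pair. Together with \eqref{eq:f}, it gives
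\begin{align*}
 g(h_1',h_2')&\le\alpha\bigl(|Q[z_1,z_2]|+2\Lambda+6(2J-s)\Lambda\bigr),\\
 f(y_i,h_i')&\le\alpha\bigl(|Q[y_i,z_i]|+\Lambda\bigr).
\end{align*}
The corresponding term of kind (b) is therefore at most $\alpha(d+4\Delta+4\Lambda+6(2J-s)\Lambda)$. This suffices, since $5\Delta\le2\Lambda$.
\end{proof}

Now suppose that $d(u,v)\le3D/2$. Split a shortest path from $u$ to $v$ as above, and apply (H2) to both halves. This gives linked hubs whose clusters are at distance at most $3D/2+2\Lambda$. By Lemma~\ref{lem:g} and \eqref{eq:f}, the same calculation yields a $(u,v)$-term that is at most
\begin{equation}\label{eq:term}
 \alpha\bigl(d(u,v)+4\Lambda+6(2J+1)\Lambda\bigr)\le\alpha\bigl(d(u,v)+\eta D\bigr)-\Delta .
\end{equation}
If $D<d(u,v)\le3D/2$, then (V2) shows that the new watcher is at most $(1+\eta)\alpha\,d(u,v)$. If $d(u,v)\le D$, then the old watcher gives this bound. So the new watchers are $(3D/2,(1+\eta)\alpha)$-watchers.

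\subsection{Running-Time Analysis}\label{sec:time}

Suppose that $k$ new watchers are requested. Since hub lists are small and $G$ has $\Ot(n)$ edges, there are $\Ot(n)$ variables $f$ and $g$ and $\Ot(n)$ terms of kind (a). By (C3) and Lemma~\ref{lem:reps}, representatives are assigned $\Ot(n)$ times. Each assignment requires either one old watcher or a small number of terms of kind (b). Each new watcher requires one old watcher and a small number of terms. Each edge length occurs in a small number of terms.

By Lemmas~\ref{lem:anchors}, \ref{lem:hubs} and~\ref{lem:variables}, the whole construction takes $\Ot(n+q+k)$ time and requests $k+\Ot(n)$ old watchers. A new watcher changes at most $4D/\Delta+2$ times more than its old watcher.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S:=\lceil\log_{3/2}(2nW)\rceil$ and $\eta:=\eps/(4S)$. For $0\le i\le S$, let $D_i:=\frac12(3/2)^i$ and $\alpha_i:=(1+\eta)^i\le1+\eps$. The constant that is $0$ if $u=v$ and $\infty$ otherwise is a $(D_0,\alpha_0)$-watcher. We stack $S$ copies of the construction and update them from the bottom up. Every finite distance is at most $D_S$, so the top watchers maintain estimates of stretch $1+\eps$.

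The costs add over the scales and do not multiply. The ratio $D/\Delta$ is the same at all scales, so every watcher changes at most $S(4D/\Delta+2)$ times. The factors hidden in $\Ot(\cdot)$ thus have one small bound that is valid at every scale. If $k$ watchers are requested at the top, each scale receives at most $k+S\cdot\Ot(n)$ requests. The total time is $\Ot(n+q+k)$.

To answer a query for $u\ne v$, return the least $(u,v)$-term over all scales, or $\infty$ if there is none. This takes small time, and the answer is at least $d(u,v)$. If $d(u,v)$ is finite, then $D_i<d(u,v)\le D_{i+1}$ for some $i$, and \eqref{eq:term} bounds the answer by $(1+\eps)\,d(u,v)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Because the algorithm is deterministic, the updates may depend on its earlier answers. It uses neither an embedding nor the graph minor structure theorem.

\subsection{Other Graph Classes}

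The excluded minor is used only to bound the number of edges and in the first half of the proof of Lemma~\ref{lem:bottleneck}. Since the dependence on $t$ is polynomial, $t$ need not be constant. For fixed $\eps$ and polynomially bounded lengths, the update and query times remain polylogarithmic for graphs of polylogarithmic Euler genus, and they are $n^{o(1)}$ whenever $t=n^{o(1)}$.

\subsection{Applications}

With $q=0$, Theorem~\ref{thm:main} gives a static oracle of stretch $1+\eps$ with near-linear preprocessing time for every proper minor-closed class. W{\l}odarczyk \cite{Wlodarczyk} obtained such an oracle for apex-minor-free graphs, and pointed out that the oracles for general minor-free graphs \cite{AG,CCLMST} take far longer to construct.

\subsection{Future Work}

Theorem~\ref{thm:main} does not handle insertions, so it does not subsume Theorem~\ref{thm:old}. Is there a fully dynamic oracle of stretch $1+\eps$ with polylogarithmic update and query time, even for planar graphs? The exponent in $\Psi$ is large, and it would also be useful to reduce it.

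\appendix

\section{Separating the Sources}\label{app:separation}

We alternate between separators and random partitions, following a pattern used by Cohen-Addad et al.\ \cite{CLPP}. We need the padded decomposition theorem \cite{Bartal}: there is an absolute constant $c_0$ such that, for every metric on at most $N$ points and every $L>0$, there is a random partition into parts of diameter at most $L$ in which each fixed set of diameter at most $r$ is split with probability at most $c_0r\log N/L$. Infinite distances are handled by treating each component separately.

For a set $Z$ of coarse clusters, let $U-Z$ be obtained from $U$ by deleting all cells whose guard is in $Z$.

\begin{lem}\label{lem:local}
For each nonempty set $A'$ of cells and each integer $L\ge1$, there is a set $Z$ of at most $z:=32t^4p(L+1)^2$ coarse clusters such that every set of surviving cells of $A'$ with pairwise distances at most $L$ in $U-Z$ has at most $|A'|/2$ elements.
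\end{lem}

\begin{proof}
Let $\mu:=1/(32t^4p(L+1))$. If $\mu|A'|^2<1$, let $Z$ consist of the guards of the cells of $A'$.

Otherwise, start with $Z=\emptyset$ and go through the pairs in $A'\times A'$. If the current pair is joined by a walk with at most $L$ steps that avoids $Z$, select one such walk. As soon as a cluster guards at least $\mu|A'|^2$ selected walks, add it to $Z$. At the end, $|Z|\le(L+1)/\mu=z$, and each cluster guards at most $\mu|A'|^2+1\le2\mu|A'|^2$ selected walks.

Suppose that $A''\subseteq A'$ has more than $|A'|/2$ elements and pairwise distances at most $L$ in $U-Z$. Then a walk was selected for every pair in $A''\times A''$. These walks give routes with at most $L+1$ stops. Each cluster guards less than a fraction $8\mu=1/(4t^4(L+1)p)$ of them, contradicting Lemma~\ref{lem:bottleneck}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separation}]
Let $\nu:=\lceil\log N\rceil$ and $L:=\lceil4c_0R\nu^2\rceil$. Apply the following recursion to $A$. Given a set $A'$ with $|A'|\le b$, stop. Otherwise take the set $Z_{A'}$ from Lemma~\ref{lem:local}. Randomly partition the surviving cells of $A'$ into parts of diameter at most $L$ in the metric of $U-Z_{A'}$, and recurse on each part.

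Each part has at most $|A'|/2$ elements. So sets with more than $b$ elements occur at no more than $\nu$ depths, and there are at most $|A|/b$ of them at each depth. Let $Z'(a)$ be the union of the sets $Z_{A'}$ with $a\in A'$. Then $|Z'(a)|\le\nu z$ and $|\bigcup_aZ'(a)|\le\nu z|A|/b$.

Fix a cell $c$. We follow a set $X$ down the recursion, starting with the first cells of all given walks that end at $c$. When the set $A'\supseteq X$ is processed, discard from $X$ every cell whose walk to $c$ does not avoid $Z_{A'}$. What remains has diameter at most $2R$ in $U-Z_{A'}$, and it is determined before $A'$ is partitioned. It is therefore split with probability at most $1/(2\nu)$.

With probability at least $1/2$, the set $X$ is never split, and so it ends with at most $b$ elements. A cell $a$ whose walk to $c$ avoids $Z'(a)$ is never discarded. Hence, with probability at least $1/2$, there are at most $b$ such cells.

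Perform $\nu+1$ independent runs. With positive probability, each of the at most $N$ cells $c$ succeeds in some run. Fix such an outcome, and let $Z(a)$ be the union of the sets $Z'(a)$ over all runs. The lemma follows with $\zeta:=(\nu+1)\nu z$.
\end{proof}

\section{Data Structures}\label{app:ds}

\subsection{Representatives}

\begin{lem}\label{lem:reps}
Let $F$ be a nonempty shrinking set of initial size $l\le n$. Suppose that $k$ clients arrive over time, each of which must from then on be assigned to a current element of $F$. This can be done with $O(k\log n+l)$ assignments in $\Ot(k+l)$ time.
\end{lem}

\begin{proof}
Using a heap, assign each new or displaced client to an element with the fewest clients. Since $F$ only shrinks, no element ever has more than $k/|F|+1$ clients. Order the elements by the time at which they leave, with those that never leave at the end. Just before the $i$th element from the end leaves, $|F|\ge i$, so it displaces at most $k/i+1$ clients. Sum over $i\le l$.
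\end{proof}

\subsection{Variables}

\begin{lem}\label{lem:variables}
The variables of Section~\ref{sec:oracle} can be maintained in small time per variable, per term ever created, and per update.
\end{lem}

\begin{proof}
Each variable keeps its terms in a heap. Each variable, old watcher and edge keeps a list of the terms in which it occurs. When one of them changes, we recompute those terms and put the variables that own them in a priority queue, arranged in the order of evaluation. We also queue a variable when it gains or loses a term.

Variables and old watchers change a small number of times, so they cause each term to be recomputed a small number of times. An update changes one edge length, which occurs in a small number of terms.

It remains to notice when a pair $(h_1,h_2)\in\HH(u)\times\HH(v)$ becomes linked. Whenever the $(u,v)$-terms are needed, we store a term for every pair in $\HH(u)\times\HH(v)$, adding to these as the two lists grow. This is still a small number of terms. A term for an unlinked pair has value $\infty$ and waits in a dictionary under $(h_1,h_2)$ until $g(h_1,h_2)$ is created. This causes one further recomputation per term.
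\end{proof}

\end{document}
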